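\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{construction}[equation]{Construction}
\newtheorem{notation}[equation]{Notation}
\newtheorem{remark}[equation]{Remark}

\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Spec}{Spec}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Mb}{\overline{\mathcal{M}}}
\newcommand{\bchi}{\bar\chi}

\begin{document}

\title{Symmetric differentials on the moduli spaces of curves of large genus}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 14H10; Secondary 14D23, 14H37, 32Q45}

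\begin{abstract}
We prove that for all sufficiently large $g$, and for all $n$, every smooth projective variety birational to the moduli space of $n$-pointed curves of genus $g$ has big cotangent bundle. We first construct sections of powers of $\kappa_1$ that vanish to high order along the boundary and along all twisted sectors of $\Mb_g$. We then use them to cancel the poles of the determinant of the Kodaira--Spencer map.
\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

A \emph{symmetric differential} on a smooth complex projective variety $Y$ is a section of $\Sym^s\Omega_Y$ for some $s>0$. Like pluricanonical forms, symmetric differentials are birational invariants. The cotangent bundle is called \emph{big} if the tautological line bundle on $\mathbb P(\Omega_Y)$ is big, that is, if $h^0(\Sym^s\Omega_Y)$ has the maximal order of growth $s^{2\dim Y-1}$. Such a variety is of general type \cite{CP}. The converse is far from true: smooth hypersurfaces of dimension at least two in projective space carry no symmetric differential at all \cite{Sa}.

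The coarse moduli space $M_g$ of curves of genus $g$ is of general type for $g\geq 24$, by Harris--Mumford \cite{HM} and Eisenbud--Harris \cite{EH}. One is thus led to ask whether its smooth projective models have symmetric differentials. Hodge theory provides many of them if one passes to a level cover and allows logarithmic poles at infinity (Zuo \cite{Zu}, Brunebarbe \cite{Br1}), and the boundary can be dealt with by increasing the level (see \cite{Br2}). On a compact variety they can be obtained from infinite linear representations of the fundamental group \cite{BKT}. None of this applies to $M_g$ itself, which is simply connected \cite{Ma}. As far as we know, no non-zero symmetric differential on a smooth projective model of $M_g$ appears in the literature, for any $g$.

Our main results are the following.

\begin{theorem}[Theorem \ref{main}]\label{first}
There is $g_0$ such that, for all $g\geq g_0$ and all $n\geq0$, every smooth projective variety birational to $M_{g,n}$ has big cotangent bundle.
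\end{theorem}

\begin{theorem}[Corollary \ref{sub}]\label{second}
For $g\geq g_0$ there is a dense open set $U\subset M_g$ of curves without automorphisms with the following property. Let $W\subset U$ be an irreducible subvariety. Suppose that, at some smooth point $[X]$ of $W$, some tangent vector $\xi\in H^1(X,T_X)$ to $W$ induces an isomorphism $H^0(X,\omega_X)\to H^1(X,\mathcal O_X)$. Then every smooth projective model of $W$ has big cotangent bundle.
\end{theorem}

The determinant of the Kodaira--Spencer map, familiar from the Arakelov inequality \cite{Fa}, is a symmetric differential with values in a negative line bundle. On a resolution of $\overline M_g$ it has poles over the boundary and over the loci of curves with automorphisms. Cancelling such poles with a modular form that vanishes to high order is a classical device; compare Nadel \cite{Na}. The difficulty lies in the automorphisms. For pluricanonical forms they impose no condition, by the computation of ages in \cite{HM}. Here, on the contrary, every twisted sector of $\Mb_g$ has to be taken into account, and the required order of vanishing can be as large as a multiple of $g$. We show in Theorem \ref{sectors} that all these conditions together cost only a proportion $O(g^{-1/2})$ of the sections of a high power of $\kappa_1$.

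Counting conditions against a volume is the method used by Tai for $A_g$ \cite{Ta}. For symmetric differentials on surfaces with quotient singularities it was used by Bogomolov--de Oliveira \cite{BdO} and Roulleau--Rousseau \cite{RR}. The volumes that occur here are Weil--Petersson volumes, and we rely on the estimates of Mirzakhani \cite{Mi} and Mirzakhani--Zograf \cite{MZ}. The number $g_0$ given by the proof is very large, and we do not compute it.

\subsection{Plan of the sections}
Section 2 fixes the notation and states the results that we quote. In Section 3 we find sections that vanish to high order along the divisor of irreducible nodal curves. In Section 4 we describe the twisted sectors of $\Mb_g$ and compare their conormal bundles with $\psi$ classes. In Section 5 we count the conditions that they impose. In Section 6 we bound the poles of the Kodaira--Spencer determinant, and we prove Theorems \ref{first} and \ref{second}.

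\section{Preliminaries}

\subsection{General conventions}\label{conv}
We work over $\mathbb C$. Degrees of maps and intersection numbers on Deligne--Mumford stacks are taken in the sense of stacks. We write $D\leq D'$ if $D'-D$ is pseudo-effective.

Let $Y$ be a projective variety, or a smooth proper connected Deligne--Mumford stack with projective coarse space and trivial generic stabilizer. For a $\mathbb Q$-line bundle $D$ on $Y$ we put
\[
\mathrm v(D)=\lim_k\, h^0(Y,kD)/k^{\dim Y},
\]
where $k$ is sufficiently divisible. We use the following facts \cite[Sections 1.4 and 2.2]{La}. The function $\mathrm v$ extends continuously to real classes, and is positive exactly on big classes. Twisting $kD$ by a fixed line bundle does not change the limit. On nef classes $\mathrm v(D)=\int\exp(D)$, and this is increasing for $\leq$. If $D_1,\dots,D_c$ are nef line bundles on a projective variety, Fujita's vanishing theorem gives, for $a\in\mathbb N^c$,
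\begin{equation}\label{fujita}
h^0\Big(\sum a_jD_j\Big)\leq\int\exp\Big(\sum a_jD_j\Big)+O(|a|^{\dim Y-1}).
\end{equation}

Several statements depend on a positive integer $L$. \emph{The letter $C$ denotes a constant that depends at most on $L$}. Its value may change from one occurrence to the next.

\subsection{Notation for $\Mb_{g,n}$, and some results on volumes}
Our reference for the stack $\Mb_{g,n}$ is \cite{ACG}. We write $\lambda$ for the determinant of the Hodge bundle $\mathbb E$, $\delta$ for the boundary, and $\delta_0$ for the divisor of curves with a non-separating node. The class
\[
\kappa=\kappa_1=12\lambda+\sum\psi_i-\delta
\]
is ample. The classes $\psi_i$ are nef and big. The class $\kappa$ is additive under gluing.

If $\pi\colon\Mb_{g,n+1}\to\Mb_{g,n}$ forgets the last point, then $\kappa=\pi^*\kappa+\psi_{n+1}$, $\delta_0=\pi^*\delta_0$ and $\pi^*\psi_i\leq\psi_i$. With $\chi=2g-2+n$ and $i\leq n$ we have
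\begin{equation}\label{push}
\begin{aligned}
\pi_*(\kappa\,\psi_{n+1})&=(\chi+1)\kappa,&\qquad \pi_*(\psi_{n+1}^2)&=\kappa,\\
\pi_*(\psi_i\,\psi_{n+1})&=\chi\psi_i,& \pi_*(\delta_0\,\psi_{n+1})&=\chi\delta_0.
\end{aligned}
\end{equation}
If $\gamma\colon\Mb_{g-1,n+2}\to\Mb_{g,n}$ glues the last two points, then $\gamma^*\kappa=\kappa$, $\gamma^*\psi_i=\psi_i$, and
\begin{equation}\label{glue}
\gamma^*\delta_0=\delta_0-\psi_{n+1}-\psi_{n+2}+B
\end{equation}
for an effective boundary divisor $B$.

For real numbers $c_i\geq0$ we set
\[
V_{g,n}(c)=\int_{\Mb_{g,n}}\exp\Big(\kappa+\sum c_i\psi_i\Big),\qquad V_{g,n}=V_{g,n}(0).
\]
Thus $(2\pi^2)^{3g-3+n}V_{g,n}(c)$ is the Weil--Petersson volume with boundary lengths $2\pi\sqrt{c_i}$. We also set
\[
u(0)=1,\qquad u(\chi)=(\sqrt2/\pi)^{\chi}\,\chi!\,\chi^{-3/2}\quad\text{for }\chi\geq1.
\]

\begin{theorem}[{\cite[Section 3]{Mi}, \cite[Theorem 1.2]{MZ}}]\label{volumes}
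The following hold, with an absolute constant $C$.
\begin{enumerate}
\item $V_{g,n}(c)\leq V_{g,n}\exp\big(\pi\sum\sqrt{c_i}\big)$ whenever $2g-2+n>0$.
\item $V_{g,n+1}\leq C(2g-2+n)V_{g,n}$ whenever $2g-2+n>0$.
\item $C^{-1}u(2g-2)\leq V_{g,0}\leq C\,u(2g-2)$ for $g\geq2$.
\end{enumerate}
\end{theorem}

\noindent By induction on $n$, starting from $V_{g,0}$, $V_{1,1}$ or $V_{0,3}$, it follows that
\begin{equation}\label{upper}
V_{g,n}\leq C^{n+1}u(2g-2+n).
\end{equation}

\section{Vanishing along the boundary}

In this section we prove the following statement.

\begin{proposition}\label{boundary}
Fix $L$. For all sufficiently large $g$, the class $\kappa-L\delta_0$ is big on $\Mb_g$.
\end{proposition}

A direct count of conditions works only for small $L$. We instead iterate the restriction to the boundary. The terms $\Lambda^J/J!$ that appear are the counterpart of the Poisson law for short geodesics of Mirzakhani and Petri \cite{MP}.

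Fix $g\geq3$ and $J\geq1$. For $0\leq j\leq J$ and $0\leq t\leq L$, put
\[
\mathcal X_j=\Mb_{g+J-j,\,2j},\qquad P_j=\kappa+L\sum\psi_i,\qquad \mathrm v_j(t)=\mathrm v(P_j-t\delta_0),
\]
the volume being taken on $\mathcal X_j$.

\begin{lemma}\label{restriction}
For $j<J$ we have $\mathrm v_j(t)\leq \mathrm v_j(L)+\int_t^L\mathrm v_{j+1}(s)\,ds$.
\end{lemma}

\begin{proof}
Let $0\leq t<t'\leq L$ be rational, and let $k$ be sufficiently divisible. Filter the sections of $kP_j$ by their order along $\delta_0$. The gluing map $\gamma\colon\mathcal X_{j+1}\to\mathcal X_j$ surjects onto the reduced divisor $\delta_0$, so
\[
h^0(k(P_j-t\delta_0))-h^0(k(P_j-t'\delta_0))\leq\sum_{kt\leq i<kt'}h^0\big(\gamma^*(kP_j-i\delta_0)\big).
\]
Let $\Psi=\psi_{2j+1}+\psi_{2j+2}$. By \eqref{glue},
\[
\gamma^*(kP_j-i\delta_0)=k(P_{j+1}-t\delta_0)-(kL-i)\Psi-(i-kt)\delta_0-iB .
\]
Some multiple $a_0\Psi$ is effective. Hence each summand is at most $h^0(k(P_{j+1}-t\delta_0)-a\Psi)$ for some $0\leq a<a_0$. Letting $k\to\infty$, we get
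\[
\mathrm v_j(t)-\mathrm v_j(t')\leq(t'-t)\,\mathrm v_{j+1}(t).
\]
The lemma follows by taking Riemann sums.
\end{proof}

\begin{lemma}\label{pointed}
There is $J$, depending only on $L$, with the following property. For each $g\geq3$ there is a rational $t\geq L$ such that $\kappa+t\sum\psi_i-t\delta_0$ is $\mathbb Q$-effective on $\Mb_{g,2J}$.
\end{lemma}

\begin{proof}
Suppose that $\mathrm v_j(L)=0$ for all $j<J$. Applying Lemma \ref{restriction} $J$ times gives $\mathrm v_0(0)\leq \frac{L^J}{J!}\mathrm v_J(0)$. On the other hand, by Theorem \ref{volumes} and \eqref{upper},
\[
\mathrm v_J(0)=V_{g,2J}(L,\dots,L)\leq C^{J}u(2g+2J-2),\qquad \mathrm v_0(0)\geq C^{-1}u(2g+2J-2).
\]
Thus $J!\leq C^{J}$, which is false if $J$ is large in terms of $L$. We fix such a $J$. Then $P_j-L\delta_0$ is big for some $j<J$.

It remains to pass from $j$ to $j+1$. Suppose that $\kappa+t\sum\psi_i-t\delta_0$ is $\mathbb Q$-effective on $\mathcal X_j$. For some rational $t'\geq t$, the class $\kappa+t\sum\psi_i-t'\delta_0$ is represented by an effective $\mathbb Q$-divisor whose support does not contain $\delta_0$. Pull it back by $\gamma$. By \eqref{glue}, and because $B$ and the $\psi_i$ are $\mathbb Q$-effective, $\kappa+t'\sum\psi_i-t'\delta_0$ is $\mathbb Q$-effective on $\mathcal X_{j+1}$.
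\end{proof}

\begin{proof}[Proof of Proposition \ref{boundary}]
Suppose that $a\kappa+t\sum\psi_i-t\delta_0$ is pseudo-effective on $\Mb_{g,n+1}$. Multiply it by the nef class $\psi_{n+1}$ and push forward. By \eqref{push}, the class $a'\kappa+t\sum\psi_i-t\delta_0$ is pseudo-effective on $\Mb_{g,n}$, where
\[
a'+t=(a+t)\Big(1+\frac1{2g-2+n}\Big).
\]
Apply Lemma \ref{pointed} with $2L$ in place of $L$, and forget the $2J$ points in this way. With $\beta=(1+\frac1{2g-2})^{2J}$, we find that
\[
\Big(\frac{\beta}{2L}+\beta-1\Big)\kappa-\delta_0
\]
is pseudo-effective on $\Mb_g$. For large $g$ the coefficient of $\kappa$ is less than $1/L$. Since $\kappa$ is ample, this concludes the proof.
\end{proof}

\section{The twisted sectors of $\Mb_g$}

From now on $g\geq4$.

\subsection{Definition of the weighted order}
The inertia stack of $\Mb_g$ parametrizes pairs $(X,\sigma)$ with $\sigma\in\Aut(X)$. It is smooth, and it is finite and unramified over $\Mb_g$. A \emph{twisted sector} is a connected component $Z$ on which $\sigma\neq1$. Near $(X,\sigma)$, a chart of $Z$ is the fixed locus of $\sigma$ in the Kuranishi space of $X$. The group $\Aut(X)$ acts faithfully on that space.

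The restriction of $\Omega_{\Mb_g}$ to $Z$ splits into eigenbundles $N_w$, on which $\sigma$ acts by $\exp(2\pi iw)$, for rational $w\in[0,1)$. We call $w$ the \emph{weight}. We have $N_0=\Omega_Z$, and $N=\bigoplus_{w>0}N_w$ is the conormal bundle.

Choose coordinates $z_j$ on the Kuranishi space that are eigenvectors of $\sigma$, of weights $w_j$. Let $\mathfrak a_x$ be the ideal generated by the monomials $\prod z_j^{a_j}$ with $\sum w_ja_j\geq x$. Any eigenfunction of weight $w$ is a sum of monomials with $\sum w_ja_j\in w+\mathbb N$, so it lies in $\mathfrak a_w$. Therefore the ideals $\mathfrak a_x$ do not depend on the coordinates. Their successive quotients are the vector bundles on $Z$
\[
S_x=\bigoplus_{\sum wa_w=x}\ \bigotimes_{w>0}\Sym^{a_w}N_w .
\]

\begin{definition}
Let $F$ be a section of a line bundle on $\Mb_g$. We write $\ord_Z F\geq x$ if $F$ lies in $\mathfrak a_x$ at every point of $Z$.
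\end{definition}

\begin{definition}\label{moving}
An irreducible component of $X$ is \emph{fixed} if $\sigma$ is the identity on it, and \emph{moving} otherwise. The \emph{moving degree} $m(X,\sigma)$ is the degree of $\omega_X$ on the union of the moving components. We write $m(Z)$ for its value at a general point of $Z$.
\end{definition}

\noindent We have $1\leq m(Z)\leq2g-2$. Fixed components specialize to unions of fixed components, so $m(X,\sigma)\leq m(Z)$ at every point of $Z$.

\subsection{The quotient curves}\label{quotients}
We describe a twisted sector as a moduli space of cyclic covers, as is done in low genus in \cite{Pa1,Pa2}. Let $(X,\sigma)$ be a general point of $Z$, and let $m=m(Z)$. No node of $X$ can be smoothed equivariantly. In particular, every node lies on a moving component.

\begin{notation}
Let $v$ run over the $r$ orbits of $\sigma$ on the components of $X$. Let $X_v$ be the normalization of the union of the components in $v$, and let $\chi_v$ be the degree of $\omega_X$ on it. The automorphism $\sigma$ acts on $X_v$ with some order $d_v$, and the quotient $\bar X_v$ is a connected curve of some genus $h_v$. We mark on $\bar X_v$ the images of the branches of the nodes, which we call \emph{nodal points}, and the remaining branch points of $X_v\to\bar X_v$. Their numbers are $n_v$ and $b_v$. We put
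\[
\bchi_v=2h_v-2+n_v+b_v,\qquad \nu=\sum n_v .
\]
\end{notation}

For a fixed orbit, $d_v=1$, $b_v=0$, $n_v\geq1$ and $\bchi_v=\chi_v$. For a moving orbit, $d_v\geq2$. If $e_1,\dots,e_{b_v}$ are the ramification indices over the non-nodal branch points, the Riemann--Hurwitz formula reads
\[
\chi_v/d_v=\bchi_v-\sum 1/e_i>0 .
\]
This number is at least $1/42$, as in Hurwitz's bound, and it is also at least $\bchi_v/2-1$. Hence, for moving $v$,
\begin{equation}\label{hurwitz}
1\leq\bchi_v,\qquad d_v\bchi_v\leq84\chi_v,\qquad 2h_v-2+n_v\leq\chi_v/2 .
\end{equation}
The gluing of $X$ induces an involution $p\mapsto p'$ on the set of nodal points. It sends points of fixed orbits to points of moving orbits. Since $2h_v+n_v+b_v\leq3\bchi_v$, we deduce that
\begin{equation}\label{small}
r+\sum_{v}d_v(n_v+b_v+1)+\sum_{v\text{ moving}}d_v(h_v+\bchi_v)\leq Cm .
\end{equation}

Let $Z^\circ\subset Z$ be the open substack where $X$ has the generic number of nodes. The choices of an ordering of the orbits, of the nodal points on each $\bar X_v$, and of the other marked points on each $\bar X_v$, form a finite \'etale cover of $Z^\circ$ of degree
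\begin{equation}\label{labels}
r!\prod_v n_v!\,b_v! .
\end{equation}
We call a connected component $Z'$ of this cover a \emph{labelled sector}. Its \emph{type} consists of $m$ and of the ordered list $(d_v,h_v,n_v,b_v)_v$. Deformations of the pointed curves $\bar X_v$ lift uniquely to the covers and to the gluing. So $Z'$ is \'etale over $\prod_v\M_{h_v,n_v+b_v}$. We denote the degree of this map by $\deg Z'$.

\begin{lemma}\label{degrees}
The sum of $\deg Z'$ over all labelled sectors of a given type is at most $C^m m^{\nu/2}$.
\end{lemma}

\begin{proof}
It suffices to count the pairs $(X,\sigma)$ with given labelled quotients $\bar X_v$. The possibly disconnected cover $X_v$, with its action, is determined by a homomorphism to $\mathbb Z/d_v$ from the fundamental group of the punctured curve $\bar X_v$. There are at most $d_v^{2h_v+n_v+b_v}$ of these. There are at most $2^\nu\nu^{\nu/2}$ involutions $p\mapsto p'$. The gluing of the fibre over $p$ to the fibre over $p'$ is equivariant, so it is determined by the image of one point. This leaves at most $\prod d_v^{n_v}$ choices. The bound now follows from \eqref{small}.
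\end{proof}

\subsection{The conormal bundle}
The conormal bundle of a twisted sector has one part that comes from the components and one that comes from the nodes. The second is a sum of products of cotangent lines; see \cite[Section 2]{HM}, and \cite[Section 4]{Pa1} for the complete description in genus $1$. To bound the first part by cotangent lines as well, we add auxiliary points.

\begin{construction}\label{cover}
Fix a labelled sector $Z'$ over $Z$. Put $\rho_v=3\bchi_v$ if $v$ is moving, and $\rho_v=0$ if $v$ is fixed. Let
\[
T_v\subset\Mb_{h_v,\,n_v+b_v+\rho_v}
\]
be the intersection of $\rho_v$ general divisors in a large multiple of $\kappa$. If this intersection is finite, we keep one of its points. Then $T_v$ is irreducible, its class is proportional to $\kappa^{\rho_v}$, and it is generically finite and dominant over $\Mb_{h_v,n_v+b_v}$. We call the last $\rho_v$ marked points \emph{auxiliary}.

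Take a component of the fibre product of $Z'$ and $\prod T_v$ over $\prod\Mb_{h_v,n_v+b_v}$. Let $H$ be a smooth projective variety that is generically finite and dominant over it, and that has morphisms to $Z$ and to the $T_v$. The stack of admissible covers is proper \cite{ACV}. So we may choose $H$ in such a way that the covers extend to families of admissible covers $\widetilde X_v\to\bar X_v$ over $H$, with all connected components and all preimages of marked points defined over $H$. We write $\kappa_v$ and $\psi_p$ for the classes on $H$ pulled back from $T_v$.
\end{construction}

\begin{proposition}\label{conormal}
On $H$ we have $\kappa\leq\sum d_v\kappa_v$. Moreover, if $c$ is the rank of $N$, there are nef line bundles $\Lambda_1,\dots,\Lambda_c$ on $H$ and weights $w_1,\dots,w_c\in(0,1)$ with the following properties.
\begin{enumerate}
\item For $w>0$, the bundle $N_w|_H$ has a filtration whose associated graded bundle injects into $\bigoplus_{w_j=w}\Lambda_j$.
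\item Each index $j$ is of one of two kinds:
\begin{itemize}
\item $\Lambda_j\leq2\psi_p$ and $w_j\geq1/d_v$, for an auxiliary point $p\in\bar X_v$;
\item $\Lambda_j\leq\psi_p+\psi_{p'}$ and $w_j\geq1/(d_vd_{v'})$, for paired nodal points $p\in\bar X_v$ and $p'\in\bar X_{v'}$.
\end{itemize}
\item $\prod_j w_j^{-1}\leq C^m$.
\end{enumerate}
\end{proposition}

\begin{proof}
Mark on $\widetilde X_v$ all preimages of marked points. Its log canonical bundle is then the pull-back of that of $\bar X_v$. So $\widetilde X_v$ is stable, its $\kappa$ class is $d_v\kappa_v$, and the cotangent line at a point of ramification index $e$ over $p$ has class $\psi_p/e$. Forget all points except the divisor $D_v$ of branches of nodes, and stabilize. We obtain families $\pi\colon(X_v,D_v)\to H$ whose gluing is the family $X$ pulled back from $Z$. Forgetting points decreases the $\kappa$ and $\psi$ classes, so $\kappa\leq\sum d_v\kappa_v$.

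The gluing map gives a $\sigma$-equivariant exact sequence on $H$
\[
0\longrightarrow\bigoplus_{\text{nodes}}\mathbb L'\otimes\mathbb L''\longrightarrow\Omega_{\Mb_g}|_H\longrightarrow\bigoplus_v\pi_*\omega_{X_v/H}^{2}(D_v).
\]
The first sum is over the nodes of the general fibre, $\mathbb L'$ and $\mathbb L''$ are the cotangent lines at the two branches, and the last map is generically surjective. We examine the eigenbundles of the two outer terms.

Consider an orbit of $\ell$ nodes, lying over $p\in\bar X_v$ and $p'\in\bar X_{v'}$. Then $\ell\leq d_v$. The $\ell$ summands are permuted cyclically, so their sum splits into $\ell$ eigenbundles. Each is isomorphic to $\mathbb L'\otimes\mathbb L''$, which is nef and $\leq\psi_p+\psi_{p'}$. These are the $\Lambda_j$ of the second kind. Their weights are distinct and differ by multiples of $1/\ell$. None is zero, because the nodes cannot be smoothed equivariantly. All are multiples of $1/(d_vd_{v'})$. The product of their inverses is therefore at most
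\[
d_vd_{v'}\,\ell^{\ell-1}/(\ell-1)!\leq\exp(2d_v+d_{v'}).
\]

Now let $Q$ be the eigenbundle of weight $w>0$ of $\pi_*\omega^2_{X_v/H}(D_v)$, and suppose $Q\neq0$. Then $v$ is moving, and $w$ is a multiple of $1/d_v$. At a general point of $H$, the eigensheaves of the direct image of $\mathcal O_{X_v}$ on $\bar X_v$ have non-positive degree. Thus the fibre of $Q$ is a space of sections of a line bundle of degree at most $2\bchi_v$ on the connected curve $\bar X_v$, and the rank $q$ of $Q$ satisfies
\[
q\leq2\bchi_v+1\leq\rho_v .
\]
Since $T_v$ is general, the first $q$ auxiliary points impose independent conditions on this space. Pull back to $\widetilde X_v$ and evaluate at one preimage of each of these points. This embeds $Q$ into a sum of $q$ line bundles of classes $2\psi_p$. These are the $\Lambda_j$ of the first kind. For given $v$, the product of the inverses of their weights is at most
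\[
(d_v^{d_v}/d_v!)^{3\bchi_v}\leq\exp(3d_v\bchi_v).
\]

This proves (1) and (2), and (3) follows from \eqref{small}.
\end{proof}

\section{Vanishing along the twisted sectors}

The aim of this section is the following result.

\begin{theorem}\label{sectors}
Fix $L$. For all sufficiently large $g$ there are $k>0$ and a non-zero section $F\in H^0(\Mb_g,k\kappa)$ such that $\ord_ZF\geq kL\,m(Z)$ for every twisted sector $Z$.
\end{theorem}

\subsection{The conditions imposed by one sector}

\begin{definition}
The \emph{cost} of a twisted sector $Z$ is
\[
\mathrm{cost}(Z)=\limsup_{k\to\infty}\ k^{-(3g-3)}\sum_{x<kLm(Z)}h^0(Z,S_x\otimes k\kappa).
\]
\end{definition}

\noindent The sum in this definition bounds the codimension in $H^0(\Mb_g,k\kappa)$ of the space of sections with $\ord_ZF\geq kL\,m(Z)$.

\begin{proposition}\label{onesector}
For every labelled sector $Z'$ over $Z$, with $m=m(Z)$,
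\[
\deg(Z'/Z)\cdot\mathrm{cost}(Z)\leq C^m\deg Z'\prod_{v\text{ moving}}\bchi_v!\ \prod_{v\text{ fixed}}V_{h_v,n_v}.
\]
\end{proposition}

\begin{proof}
\emph{Step 1: passage to $H$.} Let $H$ be as in Construction \ref{cover}, and let $D$ be its degree over $Z$. Consider the stack $\mathcal T=\Spec_Z\Sym(N\oplus\kappa)$ and the variety $\mathcal T_H=\mathcal T\times_ZH$. Their rings of functions are
\[
R_Z=\bigoplus_{k,x}H^0(Z,S_x\otimes k\kappa)\ \subset\ R_H=\bigoplus_{k,x}H^0(H,S_x\otimes k\kappa).
\]
The generic stabilizer of $Z$ acts trivially on $\Omega_Z$ and faithfully on $\Omega_{\Mb_g}|_Z$. Hence it acts faithfully on $N$, and $\mathcal T$ has trivial generic stabilizer. It follows that the field extension $\mathbb C(\mathcal T_H)/\mathbb C(\mathcal T)$ has degree $D$.

Since $\kappa$ is big on $H$, the fraction field of $R_H$ is $\mathbb C(\mathcal T_H)$. So there are $D$ bihomogeneous elements of $R_H$ that are linearly independent over $R_Z$. After multiplying them by sections of multiples of $\kappa$, we may assume that they all have the same degree $k_0$ in $\kappa$. Let $x_0$ be the largest of their weights. Multiplication by these elements shows that
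\[
D\sum_{x<kLm}h^0(Z,S_x\otimes k\kappa)\leq\sum_{x<kLm+x_0}h^0(H,S_x\otimes(k+k_0)\kappa).
\]
By Proposition \ref{conormal}(1), the right hand side is at most the sum of the numbers $h^0(H,(k+k_0)\kappa+\sum a_j\Lambda_j)$ over all $a\in\mathbb N^c$ with $\sum w_ja_j<kLm+x_0$. As $\dim H+c=3g-3$, the estimate \eqref{fujita} gives
\begin{equation}\label{integral}
D\cdot\mathrm{cost}(Z)\leq\int_{\Sigma}\Big(\int_H\exp\big(\kappa+\textstyle\sum x_j\Lambda_j\big)\Big)\,dx,
\end{equation}
where $\Sigma$ is the simplex $\{x_j\geq0,\ \sum w_jx_j\leq Lm\}$. By Proposition \ref{conormal}(3), its volume is
\[
\frac{(Lm)^c}{c!\prod w_j}\leq C^m .
\]

\emph{Step 2: the coefficients of the $\psi$ classes.} Fix $x\in\Sigma$. By Proposition \ref{conormal},
\[
\kappa+\sum x_j\Lambda_j\leq\sum_v\Big(d_v\kappa_v+\sum_{p\in\bar X_v}c_p\psi_p\Big),\qquad c_p=2\sum_{j\sim p}x_j ,
\]
where $j\sim p$ means that $\psi_p$ occurs in the bound for $\Lambda_j$. Put $y_p=\sum_{j\sim p}w_jx_j$, so that $\sum y_p\leq2Lm$. For an auxiliary point $p\in\bar X_v$ we have $c_p/d_v\leq2y_p$, hence $\sqrt{c_p/d_v}\leq1+y_p$. For a nodal point $p\in\bar X_v$ paired with $p'\in\bar X_{v'}$ we have $c_p/d_v\leq2d_{v'}y_p$, hence $\sqrt{c_p/d_v}\leq d_{v'}+y_p$. For the other points $c_p=0$. By \eqref{small},
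\begin{equation}\label{roots}
\sum_v\sum_{p\in\bar X_v}\sqrt{c_p/d_v}\leq Cm .
\end{equation}

\emph{Step 3: the integral over $H$.} The degree of $H$ over $\prod\Mb_{h_v,n_v+b_v}$ is $D\deg Z'/\deg(Z'/Z)$. The inner integral in \eqref{integral} is at most this degree times $\prod I_v$, where
\[
I_v=\frac{1}{\deg(T_v/\Mb_{h_v,n_v+b_v})}\int_{T_v}\exp\Big(d_v\kappa+\sum c_p\psi_p\Big).
\]
If $v$ is fixed, Theorem \ref{volumes}(1) gives $I_v\leq V_{h_v,n_v}\exp(\pi\sum\sqrt{c_p})$.

Let $v$ be moving, and drop the index $v$. In the definition of $I$ we may replace the class of $T$ by $\kappa^\rho$. On a fibre of $\Mb_{h,n+b+\rho}\to\Mb_{h,n+b}$, the class $\kappa$ is the sum of $\rho$ nef classes, namely the pull-backs of $\psi_{n+b+i}$ from $\Mb_{h,n+b+i}$. Their product has degree $\bchi(\bchi+1)\cdots(\bchi+\rho-1)$. As $\rho=3\bchi$, the degree of $\kappa^\rho$ on the fibre is at least
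\[
\rho!\,\frac{(4\bchi-1)!}{(\bchi-1)!}=\rho!\,\frac{(4\bchi)!}{4\,\bchi!}.
\]
The dimension of $\Mb_{h,n+b+\rho}$ is at most $5\bchi$. By nefness and Theorem \ref{volumes}(1),
\begin{align*}
\int\kappa^\rho\exp\Big(d\kappa+\sum c_p\psi_p\Big)
&\leq\rho!\int\exp\Big((d+1)\kappa+\sum c_p\psi_p\Big)\\
&\leq\rho!\,(d+1)^{5\bchi}\,V_{h,n+b+\rho}\,\exp\Big(\pi\sum\sqrt{c_p/d}\Big).
\end{align*}
By \eqref{upper} we have $V_{h,n+b+\rho}\leq C^{\bchi}(4\bchi)!$. Therefore
\[
I\leq C^{d\bchi}\,\bchi!\,\exp\Big(\pi\sum\sqrt{c_p/d}\Big).
\]
The proposition follows from \eqref{small}, \eqref{integral} and \eqref{roots}.
\end{proof}

\subsection{The sum over all sectors}

\begin{proposition}\label{total}
For $1\leq m\leq2g-2$ we have
\[
\sum_{m(Z)=m}\mathrm{cost}(Z)\leq C^m\,m^{m/2}\,u(2g-2-m).
\]
\end{proposition}

\begin{proof}
We use repeatedly that $m^a/a!\leq\exp(m)$ for every integer $a\geq0$.

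Sum the inequality of Proposition \ref{onesector} over the labelled sectors above $Z$, divide by \eqref{labels}, and sum over $Z$. By Lemma \ref{degrees}, and since $1/r!\leq C^mm^{-r}$, the quantity to be estimated is at most
\begin{equation}\label{types}
C^m\sum_{\text{types}}\ \prod_{v\text{ moving}}\frac{m^{n_v/2-1}\,\bchi_v!}{n_v!\,b_v!}\ \prod_{v\text{ fixed}}\frac{m^{n_v/2-1}\,V_{h_v,n_v}}{n_v!}.
\end{equation}
By \eqref{small}, there are at most $C^m$ choices for all the entries of a type other than the genera of the fixed orbits. We fix one such choice.

For moving $v$ we have
\[
\frac{\bchi_v!}{n_v!\,b_v!}\leq3^{2h_v+n_v+b_v}(2h_v)!\leq C^{\chi_v}m^{\max(2h_v-2,0)} .
\]
The last inequality of \eqref{hurwitz} gives $\max(2h_v-2,0)+n_v/2-1\leq\chi_v/2$, both for $h_v=0$ and for $h_v\geq1$. So the first product in \eqref{types} is at most $C^mm^{m/2}$.

Put $K=2g-2-m$. If $K=0$ there is no fixed orbit, and we are done. Otherwise let $v$ run over the fixed orbits. Their genera are determined by the positive integers $\chi_v$, whose sum is $K$. Let
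\[
\mu=K!\Big/\prod\chi_v! .
\]
The largest $\chi_v$ is at least $K/r$. Hence \eqref{upper} and \eqref{small} give $\prod V_{h_v,n_v}\leq C^mu(K)/\mu$. Let $a_v=\max(n_v-2,0)$, so that $a_v\leq\chi_v$. A multinomial coefficient is non-decreasing in each of its lower entries, so
\[
\mu\geq\frac{(\sum a_v)!}{\prod a_v!}\geq\exp(-m)\prod\frac{m^{a_v}}{n_v!}.
\]
As $n_v/2-1\leq a_v/2$, the second product in \eqref{types} is at most $C^mu(K)\,\mu^{-1/2}$.

Finally, the sum $\sum_{i}\binom{a}{i}^{-1/2}$ is bounded independently of $a$. By induction on the number of parts, the sum of $\mu^{-1/2}$ over all choices of the $\chi_v$ is at most $C^r$, and $r\leq Cm$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sectors}]
Put $G=2g-2$. For $1\leq m\leq G$ we have $G!/(G-m)!\geq(G/3)^m$, and $G\leq(m+1)\max(G-m,1)$. Hence $u(G-m)\leq(C/G)^mu(G)$. By Proposition \ref{total} and Theorem \ref{volumes}(3),
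\[
\frac1{V_{g,0}}\sum_Z\mathrm{cost}(Z)\leq\sum_{m=1}^{G}\Big(\frac{C\sqrt m}{G}\Big)^m\leq\sum_{m=1}^{G}\Big(\frac{C}{\sqrt G}\Big)^m=O(g^{-1/2}).
\]
For large $g$ this is less than $1$. There are finitely many twisted sectors, and $h^0(\Mb_g,k\kappa)$ is asymptotic to $V_{g,0}\,k^{3g-3}$. So for large and divisible $k$ some non-zero section satisfies all the conditions.
\end{proof}

\section{The Kodaira--Spencer determinant}

\subsection{Definition and poles}
On $\Mb_g$, the bundle $\Omega(\log\delta)$ is the direct image of the square of the relative dualizing sheaf. Under this identification, the residue along a branch of $\delta$ is, up to sign, the biresidue of a quadratic differential at the corresponding node. Multiplication of differentials gives a map
\[
\theta\colon\Sym^2\mathbb E\longrightarrow\Omega(\log\delta).
\]

\begin{definition}
The \emph{Kodaira--Spencer determinant} $\Theta\colon\lambda^{\otimes2}\to\Sym^g\Omega(\log\delta)$ is given, in a local frame $\alpha_1,\dots,\alpha_g$ of $\mathbb E$, by
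\[
(\alpha_1\wedge\dots\wedge\alpha_g)^{2}\longmapsto\det\big(\theta(\alpha_a\alpha_b)\big)_{a,b}.
\]
\end{definition}

\noindent At a smooth curve $X$, its value on $\xi\in H^1(X,T_X)$ is the determinant of the cup product $\xi\colon H^0(\omega_X)\to H^1(\mathcal O_X)$. It is not identically zero. Indeed, let $\xi$ be the linear form on $H^0(\omega_X^2)$ given by a sum of evaluations at $g$ general points $p_i$. Then the bilinear form $\sum\alpha(p_i)\beta(p_i)$ on $H^0(\omega_X)$ is non-degenerate.

Let $M_g^0\subset M_g$ be the locus of smooth curves without automorphisms. Fix a resolution of singularities $Y\to\overline M_g$, with $Y$ projective, that is an isomorphism over $M_g^0$.

Let $E\subset Y$ be a prime divisor. Near a general point of $E$, choose analytic coordinates $(t,y)$ such that $E=\{t=0\}$ and the locus $t\neq0$ maps to $M_g^0$. Let $X$ be the stable curve that corresponds to this point. The Kuranishi space of $X$ is an unramified $\Aut(X)$-cover over $M_g^0$. So a loop around $E$ has a monodromy $\sigma\in\Aut(X)$, say of order $e$. After the substitution $t=z^e$, the map to $\overline M_g$ lifts to a holomorphic map $\varphi(z,y)$ to the Kuranishi space, which intertwines $z\mapsto\exp(2\pi i/e)z$ with $\sigma$. The dual graph of the curve is constant along $z=0$, because the point is general.

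For a section $F$ of a line bundle on $\Mb_g$, we define $\ord_EF$ as $1/e$ times the order of $\varphi^*F$ along $z=0$. We define $\ord_E\delta_0$ in the same way, using an equation of $\delta_0$. A coordinate of weight $w$ pulls back to $t^w$ times a holomorphic function of $(t,y)$. Consequently, if $(X,\sigma)$ lies in the twisted sector $Z$, then
\begin{equation}\label{compare}
\ord_ZF\geq x\quad\Longrightarrow\quad\ord_EF\geq x .
\end{equation}

\begin{lemma}\label{poles}
Express $\varphi^*\Theta$, in a frame of $\varphi^*\lambda$, as a polynomial in $dt$ and the $dy_i$. Its coefficients are $O(|t|^{-P})$, where
\[
P=2\ord_E\delta_0+6\,m(X,\sigma).
\]
\end{lemma}

\begin{proof}
Let $g'$ be the dimension of the space of $\sigma$-invariant holomorphic forms on the normalization of $X$. These spaces form a subbundle of $\varphi^*\mathbb E$ along $z=0$. Extend a frame of this subbundle to sections $\alpha_1,\dots,\alpha_{g'}$ of $\varphi^*\mathbb E$, make them invariant by averaging, and complete them to a frame.

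The preimage of the boundary is contained in $\{z=0\}$. So each entry $\varphi^*\theta(\alpha_a\alpha_b)$ is a combination of $dt/t$ and the $dy_i$, with coefficients holomorphic in $(z,y)$. Suppose that $a,b\leq g'$. Along $z=0$ the product $\alpha_a\alpha_b$ has zero biresidue at every node, so the coefficient of $dt/t$ vanishes there. This coefficient is invariant, hence it is divisible by $t$. Thus these entries have bounded coefficients in $dt$ and the $dy_i$. Each term of the determinant contains at most $2(g-g')$ other entries. The coefficients of the determinant are therefore $O(|t|^{-2(g-g')})$.

It remains to show that $g-g'\leq\ord_E\delta_0+3m(X,\sigma)$. The forms on fixed components are invariant. So $g-g'$ is at most the number of non-separating nodes plus the sum of the geometric genera of the moving components.

Consider a non-separating node with both branches on fixed components. Its smoothing parameter can be chosen invariant, and it vanishes along $z=0$, so it is divisible by $t$. The number of such nodes is thus at most $\ord_E\delta_0$. Every other node lies on a moving component. If a component has geometric genus $h$ and carries $n$ branches of nodes, then $h+n\leq3(2h-2+n)$ by stability. Summing over the moving components gives the claim.
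\end{proof}

\subsection{Bigness of the cotangent bundle}

\begin{proposition}\label{inclusion}
For all sufficiently large $g$ there are an integer $s>0$, a line bundle $A$ on $Y$ pulled back from an ample line bundle on $\overline M_g$, and a non-zero map
\[
A\longrightarrow\Sym^s\Omega_Y .
\]
Over a dense open set $U\subset M_g^0$, its image is that of a power of $\Theta$.
\end{proposition}

\begin{proof}
Apply Proposition \ref{boundary} with $L=36$ and Theorem \ref{sectors} with $L=108$. After taking powers, we obtain non-zero sections $F_1,F_2\in H^0(\Mb_g,k\kappa)$, for the same $k$, such that $F_1$ vanishes to order at least $36k$ along $\delta_0$, and $\ord_ZF_2\geq108k\,m(Z)$ for all $Z$. We may assume that $k\kappa$ descends to an ample line bundle on $\overline M_g$. Let $A$ be its pull-back to $Y$.

Since $\kappa=12\lambda-\delta$, we can form on $\Mb_g$ the composite
\[
\kappa^{\otimes k}\xrightarrow{\ F_1F_2\ }\kappa^{\otimes3k}\subset\lambda^{\otimes36k}\xrightarrow{\ \Theta^{18k}\ }\Sym^{18kg}\Omega(\log\delta).
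\]
Over $M_g^0$ this is a non-zero map $A\to\Sym^{18kg}\Omega_Y$. Let $E\subset Y$ be any prime divisor. By \eqref{compare} and the remark after Definition \ref{moving},
\[
\ord_E(F_1F_2)\geq36k\ord_E\delta_0+108k\,m(X,\sigma)=18kP .
\]
This also holds if $\sigma=1$, since then $m(X,\sigma)=0$. By Lemma \ref{poles}, the coefficients of our map are bounded near a general point of $E$. So the map is regular in codimension one, and hence on all of $Y$. We take for $U$ the locus in $M_g^0$ where $F_1F_2\neq0$.
\end{proof}

Let $g_0$ be such that Proposition \ref{inclusion} holds for all $g\geq g_0$.

\begin{theorem}\label{main}
For $g\geq g_0$ and $n\geq0$, every smooth projective variety birational to $M_{g,n}$ has big cotangent bundle.
\end{theorem}

\begin{proof}
It suffices to treat one model. Choose a smooth projective model $Y'$ with a morphism to $Y$ which, over $M_g^0$, is the $n$-fold fibre power of the universal curve. Let $\eta$ be the tautological class on $\mathbb P(\Omega_{Y'})$. Pulling back the map of Proposition \ref{inclusion}, we see that $s\eta-A$ is effective.

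The restriction of $\Omega_{Y'}$ to a general fibre $X^n$ is an extension of $\Omega_{X^n}$ by a trivial bundle. It is therefore nef. The top self-intersection of its tautological class is the same as for $\Omega_{X^n}$, namely $(2g-2)^n>0$. So $\eta$ is big on the general fibre of $\mathbb P(\Omega_{Y'})\to Y$. As $A$ is big on $Y$, the class $\eta+aA$ is big for large $a$. Hence
\[
(1+as)\eta=(\eta+aA)+a(s\eta-A)
\]
is big.
\end{proof}

\begin{corollary}\label{sub}
Let $g\geq g_0$, and let $U$ be as in Proposition \ref{inclusion}. Let $W\subset U$ be an irreducible subvariety such that $\Theta$ does not vanish identically on the tangent bundle of its smooth locus. Then every smooth projective model of $W$ has big cotangent bundle.
\end{corollary}

\begin{proof}
Choose a smooth projective model $W'$ with a morphism to $Y$. The pull-back of $A$ to $W'$ is big, because $W'\to\overline M_g$ is birational onto its image. By hypothesis the induced map $A\to\Sym^s\Omega_{W'}$ is non-zero. We conclude as in the proof of Theorem \ref{main}.
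\end{proof}

\begin{remark}
All the symmetric differentials constructed in Proposition \ref{inclusion} vanish on the tangent vectors $\xi$ whose cup product is degenerate, for instance on a single Schiffer variation. So we do not prove that $\Omega_Y$ is big in the stronger sense of Viehweg, which asks that some symmetric power, twisted by the inverse of an ample line bundle, be generically generated by its sections.
\end{remark}

\end{document}
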